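\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[The Willmore problem for Lagrangian surfaces]
{The Willmore problem for closed Lagrangian surfaces in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minicozzi proved that the Willmore functional has a minimizer among Lagrangian tori in $\C^2$. We study this problem for the other closed surfaces. In every genus $g\geq2$ and every Lagrangian regular homotopy class, we prove that the infimum is $8\pi$ and is not attained. The same holds for the Klein bottle, and for all but finitely many of the non-orientable surfaces which admit Lagrangian immersions. The main step is to show that closed Lagrangian surfaces with $W\leq8\pi$ have only finitely many topological types, although infinitely many types can be embedded. Our tool is a neck analysis which needs no bound on the genus.
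\end{abstract}
\maketitle

\section{Introduction}

Let $f:\Sigma\to\R^n$ be a smooth immersion of a closed connected surface, with area measure $\mu$ and mean curvature vector $H=\Delta f$. Its Willmore energy is
$$W(f)=\frac14\int_\Sigma|H|^2d\mu .$$
Li and Yau \cite{LY} showed that $W(f)\geq8\pi$ unless $f$ is an embedding. Among orientable surfaces of any given genus, the infimum of $W$ is less than $8\pi$ \cite{K}, and it is attained by the work of Simon \cite{S} and Bauer--Kuwert \cite{BK}.

We are interested in the same minimization among Lagrangian immersions into $\C^2$, that is, immersions whose tangent planes are mapped to their normal planes by the complex structure $J$. A Lagrangian sphere always has a multiple point. Hence the minimum in genus $0$ is $8\pi$, the energy of the Whitney immersion
\begin{equation}\label{whitney}
S^2\to\C^2,\qquad (u_1,u_2,u_3)\mapsto\frac{(u_1,u_2)}{1-iu_3}.
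\end{equation}
Its only multiple point is a transversal double point at $0$. We call its images under unitary maps, dilations and translations \emph{Whitney spheres}, and we call the double point the \emph{center}. For tori, the answer is also known.

\begin{thm}[\cite{M,LeY}]\label{torus}
The infimum of $W$ among Lagrangian tori in $\C^2$ is attained. It equals $2\pi^2$, the energy of the Clifford torus $S^1\times S^1$.
\end{thm}

Existence was proved by Minicozzi in 1995. The value was found recently by Lee and Yeon, and it also follows from the proof of the Willmore conjecture in all codimensions by Ni and Wang \cite{NW}. To our knowledge, the infimum and the existence of a minimizer have not been determined for any other closed surface.

We will treat each regular homotopy class separately. Composing the Gauss map of a Lagrangian immersion with $\det^2:U(2)/O(2)\to S^1$ gives its Maslov class $m\in H^1(\Sigma,\Z)$, which reduces to $w_1(\Sigma)$ mod $2$. By the theorem of Gromov and Lees \cite{Gr,Le}, Lagrangian immersions exist if and only if $\chi(\Sigma)$ is even, and $m$ classifies them up to Lagrangian regular homotopy.

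\begin{defi}
Let $\chi(\Sigma)$ be even, and let $m\in H^1(\Sigma,\Z)$ reduce to $w_1(\Sigma)$. We write $\beta(\Sigma,m)$ for the infimum of $W$ among smooth Lagrangian immersions $\Sigma\to\C^2$ with Maslov class $m$.
\end{defi}

Our first result is an upper bound which is independent of the topology.

\begin{thm}\label{upper}
For every $\Sigma$ and $m$, we have $\beta(\Sigma,m)\leq8\pi$.
\end{thm}

The Li--Yau inequality gives the reverse bound in any class without embeddings. The following restrictions on embeddings are known.

\begin{thm}\label{embed}
Let $\Sigma\subset\C^2$ be a closed connected embedded Lagrangian surface.
\begin{itemize}
\item[{\rm (a)}] If $\Sigma$ is orientable, then it is a torus, and its Maslov class is twice a primitive class {\rm\cite{P,V}}.
\item[{\rm (b)}] If $\Sigma$ is non-orientable, then $\chi(\Sigma)\in\{-4,-8,-12,\dots\}$ {\rm\cite{Au,N,Sh}}.
\end{itemize}
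\end{thm}

All the values in (b) occur, by a construction of Givental \cite{Gi}. For these surfaces the Li--Yau inequality says nothing. Kuwert, Li and Sch\"atzle \cite{KLS} proved that the unconstrained infimum tends to $8\pi$ with the genus, but it does so from below; see \cite{HH} for the minimizers of large genus in $\R^3$. We show that in the Lagrangian case the bound $8\pi$ holds exactly.

\begin{thm}\label{finite}
There is an integer $\chi_0$ such that every closed connected immersed Lagrangian surface in $\C^2$ with $\chi<\chi_0$ has $W>8\pi$.
\end{thm}

The blowup theory for surfaces of bounded Willmore energy, as in \cite{L,SSW}, assumes that the genus is fixed, so that $\int|A|^2$ is bounded. Here such a bound is what we have to prove. We use the following result, which holds without the Lagrangian condition. Two planes in $\R^n$ are called transversal if they meet only at $0$.

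\begin{thm}\label{limit}
Let $\Sigma_k$ be closed connected immersed surfaces in $\R^n$ with
$$W(\Sigma_k)\leq8\pi,\qquad \diam\Sigma_k=1,\qquad \chi(\Sigma_k)\to-\infty .$$
After translations, a subsequence converges to a nonzero, compactly supported integral varifold $V$ such that
\begin{itemize}
\item[{\rm 1)}] $H=-4x^\perp/|x|^2$ almost everywhere on $V$;
\item[{\rm 2)}] $V$ is not a closed immersed surface whose only multiple point is a transversal double point.
\end{itemize}
\end{thm}

For Lagrangian surfaces, 1) forces $V$ to be a Whitney sphere, and this contradicts 2). Combining these results, we arrive at the main theorem.

\begin{thm}\label{main}
In each of the following cases, $\beta(\Sigma,m)=8\pi$ and the infimum is not attained.

{\bf Orientable case:} $\Sigma$ has genus $g\geq2$ and $m$ is arbitrary, or $\Sigma$ is a torus and $m$ is not twice a primitive class.

{\bf Non-orientable case:} $m$ is arbitrary, and $\chi(\Sigma)=0$, or $\chi(\Sigma)\equiv2$ mod $4$, or $\chi(\Sigma)<\chi_0$.
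\end{thm}

\begin{rem}
Together with Theorem \ref{torus} and the case of the sphere, this solves the problem for all orientable surfaces. In the non-orientable case we leave finitely many surfaces undecided, and $\chi_0$ is not explicit. See Section 6.
\end{rem}

\section{Preliminary}

Immersed surfaces are counted with multiplicity. We write $x^\top$ and $x^\perp$ for the tangential and normal parts of the position vector. The Gauss equation $|A|^2=|H|^2-2K$ gives
\begin{equation}\label{gb}
\int_\Sigma|A|^2d\mu=4W(\Sigma)-4\pi\chi(\Sigma).
\end{equation}

\subsection{Monotonicity formula}
For an integral $2$-varifold with $H\in L^2$, put
$$\Theta(y,r)=\frac{\mu(B_r(y))}{\pi r^2}+\frac1{2\pi r^2}\int_{B_r(y)}\langle H,x-y\rangle d\mu+\frac1{16\pi}\int_{B_r(y)}|H|^2d\mu .$$
Simon's identity (see \cite{S} and \cite[Appendix]{KS}) reads
\begin{equation}\label{mono}
\Theta(y,R)-\Theta(y,r)=\frac1\pi\int_{B_R(y)\setminus B_r(y)}\Big|\frac H4+\frac{(x-y)^\perp}{|x-y|^2}\Big|^2d\mu .
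\end{equation}
As $r\to0$, $\Theta(y,r)$ tends to the density $\theta(y)$. If the support is compact, it tends to $W/4\pi$ as $r\to\infty$. In particular, a closed surface with $W\leq8\pi$ satisfies $\Theta\leq2$ and
\begin{equation}\label{bounds}
\mu(B_r(y))\leq Cr^2,\qquad \int\frac{|(x-y)^\perp|^2}{|x-y|^4}d\mu\leq C .
\end{equation}
Moreover, $\Theta(y,r)$ differs from $\mu(B_r(y))/\pi r^2$ by at most $C\|H\|_{L^2(B_r(y))}$.

\subsection{Inversion}
Let $I(x)=x/|x|^2$ and $0\notin\Sigma$. We mark the quantities on $\tilde\Sigma=I(\Sigma)$ with a tilde. At corresponding points,
\begin{equation}\label{inv}
\Big(\frac{|\tilde H|^2}4-\tilde K\Big)d\tilde\mu=\Big(\frac{|H|^2}4-K\Big)d\mu,\qquad
|\tilde H|^2d\tilde\mu=\Big|H+\frac{4x^\perp}{|x|^2}\Big|^2d\mu .
\end{equation}
Thus $W(\tilde\Sigma)=W(\Sigma)$ for closed $\Sigma$. The measure $|x^\perp|^2|x|^{-4}d\mu$ is invariant as well, and the length elements satisfy
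\begin{equation}\label{invA}
|\tilde A|\,d\tilde s\leq C\big(|A|+|x^\perp|/|x|^2\big)ds .
\end{equation}

\subsection{Convergence without a genus bound}
Bi and Zhou \cite[Theorem 1.1]{BZ} proved that under the critical Allard condition a surface has a bi-Lipschitz conformal parametrization which is $W^{2,2}$-close to a flat one. We only need the resulting curvature estimate.

\begin{thm}[\cite{BZ}]\label{eps}
For each $\delta>0$ there is $\epsilon(\delta)>0$ with the following property. If $\Sigma$ is a closed immersed surface in $\R^n$, $y\in\Sigma$, and
$$\mu(B_r(y))\leq(1+\epsilon(\delta))\pi r^2,\qquad \int_{B_r(y)}|H|^2d\mu\leq\epsilon(\delta),$$
then $\int_{B_{r/2}(y)}|A|^2d\mu\leq\delta$.
\end{thm}

We set $\epsilon_0=\epsilon(1)$. Let $\Sigma_k$ be closed immersed surfaces with $W\leq8\pi$. By \eqref{bounds} and Allard's compactness theorem \cite{A}, a subsequence converges to an integral varifold $V$ with $W(V)\leq8\pi$. By White's theorem \cite{W}, $V$ is a cycle mod $2$. For every $y$ and almost every $r$, lower semicontinuity gives
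\begin{equation}\label{lsc}
\theta_V(y)\leq\Theta_V(y,r)\leq\liminf_{k\to\infty}\Theta_{k}(y,r)\leq2 .
\end{equation}

\begin{lem}\label{conv}
Let $\Sigma_k\to V$ as above, and let $F$ be a compact subset of an open set $U$.
\begin{itemize}
\item[{\rm (a)}] The density $\theta_V$ takes only the values $0$, $1$, $2$.
\item[{\rm (b)}] If $\theta_V\leq1$ on $F$ and $\limsup\int_U|H_k|^2d\mu_k<\epsilon_0$, then $\int_F|A_k|^2d\mu_k$ is bounded.
\item[{\rm (c)}] If $V$ consists in $U$ of disjoint flat pieces of multiplicity one and $\int_U|H_k|^2d\mu_k\to0$, then $\int_F|A_k|^2d\mu_k\to0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose $0<\theta_V(y)<2$. A tangent cone at $y$ is stationary, integral, and a cycle mod $2$. Its density is less than $2$ everywhere. By \cite{AA}, its link is a finite geodesic network. Counted with multiplicity, the number of arcs leaving any point is even and less than $4$. So the link is a disjoint union of great circles. Its length is less than $4\pi$, hence there is only one circle.

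(b) Otherwise there are a subsequence and $y\in F$ with $\int_{B_r(y)}|A_k|^2d\mu_k\to\infty$ for all $r>0$. In particular, there are $y_k\in\Sigma_k$ tending to $y$. Choose a small $r$ with $\mu_V(\bar B_r(y))<(1+\epsilon_0)\pi r^2$. Theorem \ref{eps} on $B_r(y_k)$ gives a contradiction.

(c) Otherwise there are a subsequence and $y\in F$ with $\liminf\int_{B_r(y)}|A_k|^2d\mu_k>0$ for all $r>0$. Now we can fix $r$ with $\mu_V(\bar B_r(y))\leq\pi r^2$. For every $\delta>0$, Theorem \ref{eps} applies on $B_r(y_k)$ when $k$ is large, which is again a contradiction.
\end{proof}

\subsection{Gauss--Bonnet formula}

\begin{lem}\label{hol}
For any compact immersed surface $M$ with smooth boundary, orientable or not,
$$\dist\Big(\int_MKd\mu,\ 2\pi\Z\Big)\leq4\pi\Big(\int_{\partial M}|A|ds\Big)^2 .$$
\end{lem}

\begin{proof}
We may assume $\int_{\partial M}|A|ds<1/2$. Let $c:[0,L]\to\partial M$ parametrize a boundary component by arclength, and put $\ell=\int_c|A|ds$. Let $v,w$ be an orthonormal tangent frame which is parallel along $c$. As a vector in $\R^n$, $v'=A(c',v)$ is normal to $M$, and similarly for $w$. Hence $|v-v(0)|\leq\ell$, $|w-w(0)|\leq\ell$, and
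$$|\langle v(L),w(0)\rangle|=\Big|\int_0^L\langle v'(s),w(0)-w(s)\rangle ds\Big|\leq\ell^2 .$$
Since $\langle v(L),v(0)\rangle>0$, the angle from $v(0)$ to $v(L)$ has absolute value at most $\pi\ell^2/2$. This angle equals $-\int_c\kappa\,ds$ mod $2\pi$, where $\kappa$ is the geodesic curvature. We sum over the components and use $\int_MK+\int_{\partial M}\kappa=2\pi\chi(M)$.
\end{proof}

\section{Proof of Theorem \ref{upper}}

We identify $\C^2$ with $T^*\R^2$. The graph of $du$ is Lagrangian, and as long as $D^2u$ is bounded it satisfies $W\leq C\int|D^3u|^2$. First we show that a Lagrangian plane can be turned at almost no cost.

\begin{lem}\label{turn}
Let $P_t$, $0\leq t\leq1$, be a path of Lagrangian planes through $0$, and let $\epsilon>0$. There is an immersed Lagrangian annulus with $W<\epsilon$ which coincides near its inner and outer boundary with round annuli about $0$ in $P_0$ and $P_1$ respectively. Along a radial arc, its Gauss map is homotopic to $P_t$ with fixed endpoints.
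\end{lem}

\begin{proof}
Such annuli can be concatenated after scaling. So we may subdivide the path and apply a unitary map, and assume that $P_0=\R^2$ and that each $P_t$ is a graph over $\R^2$. The set of these planes is contractible. Write $P_1$ as the graph of $dq$ for a quadratic form $q$. Take a smooth function $\varphi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $L\geq1$, put
$$u(x)=\varphi\big(L^{-1}\log|x|\big)q(x).$$
Then $|D^2u|\leq C$ and $|D^3u|\leq C/(L|x|)$, and $D^3u$ is supported in $1\leq|x|\leq e^L$. Hence the graph of $du$ has $W\leq C/L$.
\end{proof}

Next we join two copies of one plane by a piece of any genus.

\begin{lem}\label{core}
Let $g\geq1$ and $\epsilon>0$. There is a connected orientable immersed Lagrangian surface of genus $g-1$ with $W<\epsilon$ and with two ends, each equal to $\{x\in\R^2:|x|\geq3\}$. On this surface, $|\det^2-1|<1$.
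\end{lem}

\begin{proof}
The curve $\zeta^2=z^{2g}-1$ has genus $g-1$ and two ends. For $t>0$, map it to $T^*\R^2$ by
$$x=(\re z,\im z),\qquad y=t(\re\zeta,-\im\zeta).$$
The image is congruent in $\R^4$ to a smooth complex curve, so it is minimal. It is Lagrangian, because $y\cdot dx=t\re(\zeta dz)$ is closed.

On $|z|>1$ we have $\zeta=\pm z^g(1-z^{-2g})^{1/2}$. This Laurent series has real coefficients, so $\re(\zeta dz)$ has no period there. Thus the two ends are the graphs of $\pm t\,dv$ for a harmonic function $v$. It follows that $\det^2=1$ on the ends, and hence everywhere, since the phase of a minimal Lagrangian surface is constant. We now cut off $v$ in $2\leq|x|\leq3$. The resulting surface has $W=O(t^2)$ and $\det^2=1+O(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
By \eqref{whitney}, we may assume $\chi(\Sigma)=2-2g$ with $g\geq1$.

Let $P$ and $P'$ be the tangent planes of \eqref{whitney} at its center. Near $0$, each sheet is the graph over its tangent plane of some $du$ with $u=O(|x|^3)$. Cutting off $u$ at a small scale $r$ makes both sheets flat near $0$ and changes $W$ by $O(r^2)$. We remove a flat disk about $0$ from each sheet. Into the holes we insert two annuli from Lemma \ref{turn}, for paths from $\R^2$ to $P$ and from $\R^2$ to $P'$. Finally, we join their inner ends by a small copy of the surface in Lemma \ref{core}.

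This gives a closed immersed Lagrangian surface $\Sigma'$ with $\chi(\Sigma')=2-2g$ and $W\leq8\pi+Cr^2+3\epsilon$. It is the union of an annulus and an orientable surface of genus $g-1$ with two boundary circles. On the second piece, $|\det^2-1|<1$. So the Maslov class is $l\alpha'$, where $\alpha'$ is dual to the cooriented central circle of the annulus and $l\in\Z$. Adding loops to one of the two paths, we obtain every $l$. The surface $\Sigma'$ is orientable exactly when $l$ is even.

It remains to see that $(\Sigma,m)$ is diffeomorphic to one of these pairs. Write $m=l\alpha$ with $\alpha$ primitive. Represent $\alpha$ by a cooriented closed $1$-manifold with the least number of components. No complementary region has two inward or two outward boundary curves, since a band sum would reduce that number. Thus the dual graph is a directed path or a directed cycle. As $\alpha$ is primitive, it is a cycle of length one. So $\alpha$ is dual to a single two-sided curve with connected complement. The complement is orientable because $w_1=l\alpha$ mod $2$, and the parity of $l$ determines how its two boundary circles are glued. The classification of surfaces completes the proof.
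\end{proof}

\section{Analysis of the neck}

In this section we prove Theorem \ref{limit}. All surfaces are closed, immersed in $\R^n$, and satisfy $W\leq8\pi$.

\subsection{Curvature on a long neck}
For $j\in\Z$, put
$$N_j=\{2^j\leq|x|\leq2^{j+1}\},\qquad a_j=\int_{N_j}|A|^2d\mu,\qquad h_j=\int_{N_j}|H|^2d\mu .$$
For sequences of fixed genus, Y.~Li \cite[Section 4]{L} controls $\int K$ on a neck by showing that the total geodesic curvature of its cross sections stays near one multiple of $2\pi$. The next lemma is a quantitative form of that technique which uses no parametrization.

\begin{lem}\label{neck}
There is $\delta_0>0$ with the following property. Suppose $a_j\leq\delta_0$ for $p\leq j\leq q$, and let $h=2\sum_{j=p}^qh_j$. Then
\begin{align}
\sum_{j=p}^qa_j&\leq h+C(a_p+a_q),\label{neck1}\\
\sum_{j=p}^q\int_{N_j}\frac{|A|}{|x|}d\mu&\leq C\sqrt{a_p+a_q}+C\sqrt{(q-p+1)h}.\label{neck2}
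\end{align}
\end{lem}

\begin{proof}
By \eqref{bounds}, $\int_{N_j}|A||x|^{-1}d\mu\leq C\sqrt{a_j}$. The coarea formula gives a regular value $r_j\in(2^j,2^{j+1})$ of $|x|$ with $\int_{|x|=r_j}|A|ds\leq C\sqrt{a_j}$. Let $G_j=\int_{B_{r_j}}Kd\mu$. By Lemma \ref{hol} and $|K|\leq|A|^2/2$,
$$\dist(G_j,2\pi\Z)\leq Ca_j,\qquad |G_{j+1}-G_j|\leq\delta_0 .$$
If $\delta_0$ is small, all the $G_j$ are therefore close to the same multiple of $2\pi$, and $|G_q-G_p|\leq C(a_p+a_q)$. Integrating $|A|^2=|H|^2-2K$ over $B_{r_q}\setminus B_{r_p}$ yields \eqref{neck1}.

Put $S_i=\sum_{j=p+i}^{q-i}a_j$. Applying \eqref{neck1} to this shorter range gives $S_i\leq h+C_1(S_i-S_{i+1})$ with $C_1>1$. Setting $\lambda=1-1/C_1$, we get $S_{i+1}-h\leq\lambda(S_i-h)$. Hence
$$S_i\leq h+\lambda^iD,\qquad D=C(a_p+a_q).$$
For the indices $i$ with $\lambda^iD>h$, the terms $a_{p+i}$ and $a_{q-i}$ are at most $2\lambda^iD$, so their square roots sum to at most $C\sqrt D$. The remaining $a_j$ have sum at most $2h$. Now \eqref{neck2} follows from the Cauchy--Schwarz inequality.
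\end{proof}

The integral in \eqref{neck2} controls how far the tangent planes can turn along the neck.

\begin{lem}\label{drift}
Let $r_k\leq R_k$. Suppose that $\Sigma_k/r_k$ and $\Sigma_k/R_k$ converge in $\R^n\setminus\{0\}$ to $Z$ and $Z'$, each a sum of two planes through $0$. If
$$\int_{r_k/2\leq|x|\leq2R_k}\Big(\frac{|A_k|}{|x|}+\frac{|x^\perp|^2}{|x|^4}\Big)d\mu_k\to0,$$
then $Z=Z'$.
\end{lem}

\begin{proof}
Take a smooth function $\xi$ with $\xi(t)=0$ for $t\leq1/2$ and $\xi(t)=1$ for $t\geq2$. Let $\psi(t)=t\xi'(t)$. For a smooth function $Q$ on the Grassmannian, put
$$\nu_k(r)=\int\psi(|x|/r)\,Q(T_x\Sigma_k)\frac{|x^\top|^2}{|x|^4}d\mu_k .$$
We integrate the divergence of $\big(\xi(|x|/r_k)-\xi(|x|/R_k)\big)Q(T_x\Sigma_k)\,x^\top/|x|^2$ over $\Sigma_k$. Since
$$\operatorname{div}\frac{x^\top}{|x|^2}=\frac{2|x^\perp|^2}{|x|^4}+\frac{\langle H_k,x\rangle}{|x|^2},\qquad|\nabla Q(T_x\Sigma_k)|\leq C_Q|A_k|,$$
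we get $\nu_k(r_k)-\nu_k(R_k)\to0$. If $Z=P_1+P_2$, then $\nu_k(r_k)\to2\pi(Q(P_1)+Q(P_2))$, and likewise for $Z'$. As $Q$ is arbitrary, $Z=Z'$.
\end{proof}

\subsection{Unbounded topology gives an almost double point}
The following is a local version of the lower bound in \cite{KLS}. We prove it without assuming orientability.

\begin{pro}\label{double}
Suppose $\diam\Sigma_k=1$ and $\int|A_k|^2d\mu_k\to\infty$. Then, for a subsequence, there are points $x_k$ and radii $\rho_k\to0$ with $\Theta_k(x_k,\rho_k)\to2$.
\end{pro}

\begin{proof}
Otherwise there is $\eta>0$ with $\Theta_k(y,\eta)\leq2-\eta$ for all $y$ and all large $k$. By \eqref{mono}, \eqref{lsc} and Lemma \ref{conv}(a),
\begin{equation}\label{one}
\text{every limit of }(\Sigma_k-y_k)/r_k\text{ with }r_k\leq2\text{ has density at most }1.
\end{equation}

Consider balls $B_{r_k}(y_k)$ with $r_k\leq2$, defined along a subsequence. We call them \emph{bad} if $\int_{B_{r_k}(y_k)}|A_k|^2d\mu_k\to\infty$, and we define their \emph{weight} as $\limsup\int_{B_{2r_k}(y_k)}|H_k|^2d\mu_k$. Bad sequences exist. Let $\Lambda$ be the infimum of their weights. By \eqref{one} and Lemma \ref{conv}(b), $\Lambda\geq\epsilon_0$.

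Put $\sigma=\epsilon_0/4$. Choose a bad sequence of weight less than $\Lambda+\sigma$, and rescale its balls to $B_1$. Along a subsequence, there is $z\in\bar B_1$ with
\begin{equation}\label{z}
\int_{B_r(z)}|A_k|^2d\mu_k\to\infty\quad\text{for every }r>0 .
\end{equation}
By the definition of $\Lambda$, we have $\liminf\int_{B_r(z)}|H_k|^2d\mu_k\geq\Lambda$ for every $r>0$. Let $\bar B_{s_k}(y_k)$ be a smallest closed ball with
$$\int_{\bar B_{s_k}(y_k)\cap B_2}|H_k|^2d\mu_k\geq\Lambda-\sigma .$$
Then $s_k\to0$. Also $y_k\to z$, because $\Lambda-\sigma>\sigma$. We move $y_k$ to the origin, and bound the curvature in $B_{1/16}$.

Balls of radius $s_k/4$ centered in $B_{1/4}$ have weight at most $\Lambda-\sigma$, so no sequence of them is bad. Hence $\int_{B_{8s_k}}|A_k|^2d\mu_k$ is bounded.

Next consider the annuli $N_j$ with $4s_k\leq2^j\leq1/16$. For large $k$,
$$\int_{B_{1/2}\setminus\bar B_{s_k}}|H_k|^2d\mu_k\leq2\sigma<\Lambda .$$
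Covering $N_j$ by a fixed number of balls of radius $2^j/4$, we see in the same way that $a_j$ is bounded uniformly in $j$ and $k$. Moreover, there is $\tau>0$ such that, for large $k$,
\begin{equation}\label{good}
\int_{N_{j-1}\cup N_j\cup N_{j+1}}\Big(|H_k|^2+\frac{|x^\perp|^2}{|x|^4}\Big)d\mu_k\leq\tau\quad\Longrightarrow\quad a_j\leq\delta_0 .
\end{equation}
Indeed, suppose this integral tends to $0$ along some $j=j_k$. Then a limit of $2^{-j_k}\Sigma_k$ is stationary and conical in $\{1/2<|x|<4\}$. By \eqref{one} and Allard's regularity theorem, it is smooth there with multiplicity one. So it consists of disjoint flat annuli, and $a_{j_k}\to0$ by Lemma \ref{conv}(c).

By \eqref{bounds}, the hypothesis of \eqref{good} fails for at most $C/\tau$ indices. The other indices form a bounded number of intervals, and \eqref{neck1} bounds $\sum a_j$ on each of them. Thus $\int_{B_{1/16}}|A_k|^2d\mu_k$ is bounded, contrary to \eqref{z}.
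\end{proof}

\subsection{A transversal double point hides bounded topology}

\begin{pro}\label{trans}
Let $S$ be a closed immersed surface whose only multiple point is a transversal double point. Suppose that the $\Sigma_k$ lie in a fixed ball, satisfy $W\leq8\pi$, and converge to $S$ as varifolds. Then $\int|A_k|^2d\mu_k$ is bounded.
\end{pro}

\begin{proof}
Let the double point be $0$, and let $Z$ be the sum of the two tangent planes there. Since $W(S)\geq8\pi$, lower semicontinuity gives
\begin{equation}\label{noconc}
W(\Sigma_k)\to8\pi,\qquad |H_k|^2\mu_k\rightharpoonup|H_S|^2\mu_S .
\end{equation}
In particular, the integral of $|H_k|^2$ over balls with radii tending to $0$ tends to $0$. By Lemma \ref{conv}(b), $\int|A_k|^2d\mu_k$ is bounded outside each neighborhood of $0$.

Assume that the total integral tends to infinity. Among the open balls which carry more than two thirds of it, choose $B_{\sigma_k}(y_k)$ with radius at most twice the infimum, and with $y_k\notin\Sigma_k$. Then $\sigma_k\to0$ and $y_k\to0$. After a translation, we may assume $y_k=0$.

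\medskip
\noindent{\it Step 1: the neck.}
Fix a metric $d$ for the convergence of varifolds with the area bound in \eqref{bounds}. By Allard's theorem, we can choose $0<\eta<d(0,Z)$ such that any stationary integral cone within distance $\eta$ of $Z$ is a sum of two transversal planes. Take $r_0$ with $d(S/r,Z)<\eta/2$ for all $r\leq r_0$. Let $s_k$ be the largest $r\leq r_0$ with $d(\Sigma_k/r,Z)\geq\eta$. It exists because $0\notin\Sigma_k$. We have $s_k\to0$, and
\begin{equation}\label{stop}
d(\Sigma_k/s_k,Z)=\eta,\qquad d(\Sigma_k/r,Z)\leq\eta\quad\text{for }s_k\leq r\leq r_0 .
\end{equation}
A subsequence of $\Sigma_k/s_k$ converges to a stationary varifold $Z'\neq Z$. By \eqref{stop}, each tangent cone of $Z'$ at infinity is a sum of two transversal planes. So $Z'$ has density $2$ at infinity.

Now let $s_k\leq t_k\leq R_k\to0$, and suppose that $\Theta_k(0,ct_k)\to2$ for every $c>0$. We claim that
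\begin{equation}\label{small}
\int_{t_k/2\leq|x|\leq2R_k}\Big(|A_k|^2+\frac{|x^\perp|^2}{|x|^4}\Big)d\mu_k\to0 .
\end{equation}
For the second term, this follows from \eqref{mono} and \eqref{noconc}. For any $r_k\in[t_k,R_k]$, a limit of $\Sigma_k/r_k$ is stationary with constant area ratio $2$ about $0$. It is therefore a cone, and by \eqref{stop} it is a sum of two transversal planes. By Lemma \ref{conv}(c), $a_j\to0$ uniformly over the annuli which meet the region in \eqref{small}. The claim now follows from \eqref{neck1}.

\medskip
\noindent{\it Step 2: $Z'$ is a sum of two planes through $0$.}
Since $Z'$ has density $2$ at infinity, \eqref{small} applies whenever $t_k/s_k\to\infty$. By a diagonal argument, there are fixed $L$ and $R$ such that $\int_{B_R\setminus B_{Ls_k}}|A_k|^2d\mu_k\leq1$ for large $k$. So the curvature integral is bounded outside $B_{Ls_k}$.

By Lemma \ref{conv}(a) and (b), $Z'$ must then have a point $z$ of density $2$. By \eqref{mono}, $Z'$ is a cone with vertex $z$. It is thus a translate of its tangent cone at infinity, and $z$ is its only point of density $2$. For every $\epsilon>0$, Lemma \ref{conv}(b) shows that the curvature integral is bounded outside $B_{\epsilon s_k}(s_kz)$. For large $k$, this ball therefore meets $B_{\sigma_k}$, and $\sigma_k\leq2\epsilon s_k$. Hence $|z|\leq3\epsilon$, and so $z=0$.

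\medskip
\noindent{\it Step 3: the energy is small compared with the inverse length of the neck.}
Choose $R_k\to0$ so slowly that $R_k/s_k\to\infty$ and $\Sigma_k/R_k\to Z$. By Step 2, \eqref{small} holds with $t_k=s_k$. Let $T_k$ be the number of annuli $N_j$ contained in $\{s_k\leq|x|\leq R_k\}$. On one of them, say $N_{j_k}$, the integral
$$b_k=\int_{N_{j_k}}\Big(|A_k|^2+\frac{|x^\perp|^2}{|x|^4}\Big)d\mu_k$$
satisfies $T_kb_k\to0$. Choose a regular value $r_k\in(2^{j_k},2^{j_k+1})$ of $|x|$ with
$$\int_{|x|=r_k}\big(|A_k|+|x^\perp|/|x|^2\big)ds\leq C\sqrt{b_k}.$$
Let $M_k$ be the part of $\Sigma_k$ in $\{|x|\geq r_k\}$, and put
$$E_k=W(\Sigma_k\setminus M_k)+W(\tilde M_k).$$
The first term tends to $0$ by \eqref{noconc}. By \eqref{inv} and \eqref{mono}, the second equals $W(\Sigma_k)-4\pi\Theta_k(0,r_k)$, which also tends to $0$. On the other hand, \eqref{inv} gives
$$W(\Sigma_k)-E_k=\int_{M_k}Kd\mu-\int_{\tilde M_k}\tilde Kd\tilde\mu .$$
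By Lemma \ref{hol} and \eqref{invA}, the right side is within $Cb_k$ of a multiple of $2\pi$. The left side tends to $8\pi$, so this multiple is $8\pi$ for large $k$. Since $W(\Sigma_k)\leq8\pi$, we conclude that
\begin{equation}\label{key}
E_k\leq W(\Sigma_k)-8\pi+Cb_k\leq Cb_k,\qquad\text{hence}\qquad T_kE_k\to0 .
\end{equation}

\medskip
\noindent{\it Step 4: the planes do not turn.}
Among the $T_k$ annuli above, consider those with $j\leq j_k$. On them, $\sum h_j\leq C(E_k+b_k)$. The same bound holds for $\tilde\Sigma_k$ on the images under $I$ of the annuli with $j\geq j_k$. We apply \eqref{neck2} to both families. Using \eqref{small}, \eqref{invA} and \eqref{key}, we obtain
$$\int_{s_k/2\leq|x|\leq2r_k}\frac{|A_k|}{|x|}d\mu_k\to0,\qquad
\int_{1/(2R_k)\leq|x|\leq2/r_k}\frac{|\tilde A_k|}{|x|}d\tilde\mu_k\to0 .$$
Here the leftover pieces at the ends have bounded ratio of radii, and they are controlled by \eqref{small} and the Cauchy--Schwarz inequality.

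By Step 1, a subsequence of $\Sigma_k/r_k$ converges to a sum $Z''$ of two planes through $0$. Lemma \ref{drift} for $\Sigma_k$ gives $Z'=Z''$. Planes through $0$ are invariant under $I$, so $R_k\tilde\Sigma_k\to Z$ and $r_k\tilde\Sigma_k\to Z''$ away from $0$. Lemma \ref{drift} for $\tilde\Sigma_k$ gives $Z=Z''$. This contradicts $Z'\neq Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
By \eqref{gb}, $\int|A_k|^2d\mu_k\to\infty$. We apply Proposition \ref{double} and move $x_k$ to $0$. Then $\Sigma_k\subset B_2$ for large $k$. By Simon's diameter estimate \cite[Lemma 1.1]{S}, the areas are bounded below, so a subsequence converges to some $V\neq0$. By \eqref{mono},
$$\int_{|x|\geq\rho_k}\Big|\frac{H_k}4+\frac{x^\perp}{|x|^2}\Big|^2d\mu_k\leq\pi\big(2-\Theta_k(0,\rho_k)\big)\to0 .$$
Passing to the limit in the first variation away from $0$ gives 1). Proposition \ref{trans} gives 2).
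\end{proof}

\section{Proof of Theorems \ref{finite} and \ref{main}}

We first solve the equation in Theorem \ref{limit} for Lagrangian surfaces. For closed immersed surfaces, characterizations of the Whitney sphere of this kind are due to Castro and Urbano \cite{CU}. We need a local statement. As in Montiel--Urbano \cite{MU}, the point is that $JH$ is dual to a closed form.

\begin{lem}\label{local}
Let $M\subset\C^2\setminus\{0\}$ be a connected smooth Lagrangian surface with $H=-4x^\perp/|x|^2$. Then $M$ lies in a plane through $0$ or in a Whitney sphere with center $0$.
\end{lem}

\begin{proof}
By \eqref{inv}, $\tilde M$ is minimal. So $M$ is real analytic, and it suffices to treat an open subset. If $x^\perp\equiv0$, then $M$ is a piece of a minimal cone, hence of a plane. We cannot have $x^\top\equiv0$, since no minimal surface of $\R^4$ lies in a sphere. Thus we may assume that $x^\top$ and $x^\perp$ do not vanish.

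The forms $\lambda=\langle Jx,\cdot\rangle$ and $\langle JH,\cdot\rangle$ are closed on any Lagrangian surface in $\C^2$. On $M$ the second equals $-4\lambda/|x|^2$, so $d|x|\wedge\lambda=0$. This means that $x^\top$ is parallel to $Jx^\perp$. Let $e_1,e_2$ be an orthonormal tangent frame with $e_1$ parallel to $x^\top$. Then $e_1\in\C x$, and $e_2$ is Hermitian orthogonal to $x$.

Take coordinates $s,t$ along the integral curves of $e_1,e_2$. The $s$-curves stay in complex lines, and $|x|$ is constant on the $t$-curves. Normalizing one $t$-curve, we can write $x=\gamma(s,t)c(t)$, where $\gamma$ is complex valued and $(c,c')$ is a unitary frame. Since $\partial_tx$ is Hermitian orthogonal to $c$, we have $\gamma=\gamma(s)$.

Therefore $\tilde M$ is parametrized by $\phi(s)c(t)$ with $\phi=1/\bar\gamma$. This surface is Lagrangian, with phase $\arg(\phi\phi'\det(c,c'))$. It is minimal, so the phase is constant. Hence $\det(c,c')$ is constant, and $\phi^2$ moves on a straight line. This line misses $0$, because $x^\perp\neq0$. We have $c''=-c+i\kappa c'$ for a real function $\kappa$, and then $\det(c,c')'=i\kappa\det(c,c')$. Thus $\kappa=0$. After a unitary map and a dilation,
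$$c(t)=(\cos t,\sin t),\qquad \re\gamma^{-2}=1 .$$
This is \eqref{whitney}, for which $\gamma=\sqrt{1-u_3^2}/(1-iu_3)$.
\end{proof}

\begin{lem}\label{global}
Let $V\neq0$ be a compactly supported integral varifold in $\C^2$ with Lagrangian tangent planes. Suppose that $W(V)\leq8\pi$, $H=-4x^\perp/|x|^2$, and $\theta_V\in\{0,1,2\}$ everywhere. Then $V$ is a Whitney sphere with multiplicity one.
\end{lem}

\begin{proof}
Let $\mathcal R$ be the set of points of $\spt V\setminus\{0\}$ near which $V$ is a smooth surface of constant multiplicity. Away from $0$, $H$ is locally bounded. By Allard's theorem and elliptic regularity, $\mathcal R$ is dense in $\spt V$ and contains all points of density $1$ other than $0$. Let $\mathcal D=\{y\neq0:\theta_V(y)=2\}$.

Suppose $y\in\mathcal D$. By \eqref{mono} and $W(V)\leq8\pi$, we also have $H=-4(x-y)^\perp/|x-y|^2$. So Lemma \ref{local} applies with both centers $0$ and $y$. By analyticity, an open piece of a Whitney sphere is not flat and determines the center. It follows that each component of $\mathcal R$ lies in a plane containing $\mathcal D\cup\{0\}$.

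If $\mathcal D\cup\{0\}$ lies on a line, then $\mathcal R$ has full measure. If not, all the components lie in one plane through $0$, and so does $\spt V$. In either case $x^\perp=0$ and $H=0$ almost everywhere. This is impossible for a nonzero varifold with compact support.

Hence $\mathcal D$ is empty, and $V$ is a properly embedded surface of multiplicity one in $\C^2\setminus\{0\}$. Its components are bounded, so by Lemma \ref{local} each is a Whitney sphere with the center removed. Each has energy $8\pi$, and therefore there is exactly one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Otherwise there are Lagrangian surfaces $\Sigma_k$ with $W\leq8\pi$ and $\chi\to-\infty$. We scale them to diameter $1$ and take the limit $V$ of Theorem \ref{limit}. The Lagrangian planes form a closed set, so $V$ has Lagrangian tangent planes. By 1) of that theorem, Lemma \ref{conv}(a) and Lemma \ref{global}, $V$ is a Whitney sphere. This contradicts 2).
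\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{upper}, it suffices to show that $W(f)>8\pi$ for each Lagrangian immersion $f$ in the listed classes. When $\chi(\Sigma)<\chi_0$, this is Theorem \ref{finite}. In the other cases, Theorem \ref{embed} shows that $f$ has a multiple point, which we place at $0$. If $W(f)\leq8\pi$, then \eqref{mono} gives $H=-4x^\perp/|x|^2$. By Lemma \ref{global}, $f$ parametrizes a Whitney sphere with multiplicity one. Then $\Sigma$ minus two points is an annulus, so $\Sigma=S^2$, which is not in the list.
\end{proof}

\section{A remark about the remaining surfaces}

The cases left open are the non-orientable surfaces with $\chi\in4\Z$ and $\chi_0\leq\chi\leq-4$. For these, Theorem \ref{upper} still gives $\beta\leq8\pi$, and the proof above shows that a Lagrangian immersion with $W\leq8\pi$ would have to be an embedding. We do not know whether such an embedding exists, even when $\chi=-4$.

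The hypothesis $W\leq8\pi$ in Proposition \ref{trans} cannot be weakened to $W\to8\pi$. The construction of Section 3 gives surfaces with $\chi\to-\infty$ and $W\to8\pi$ which converge to a Whitney sphere. There the two planes turn until they coincide, at a cost of order $1/T$ on a neck of length $T$. It is the estimate \eqref{key} which excludes this when $W\leq8\pi$.

\end{document}
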